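# The Razumov–Stroganov conjectures for open boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Razumov and Stroganov conjectured in 2001 that vertically symmetric alternating sign matrices, counted by link pattern, give the stationary state of the Temperley–Lieb chain on a segment. We prove this conjecture, its odd-length version, the version for vertically and horizontally symmetric matrices, and the one- and two-boundary refinements of de Gier and Rittenberg. We also extend the periodic correspondence of Cantini and Sportiello from one spectral parameter to all $2n$. The proofs use half of a gyration step to turn fully packed loops into a model whose Yang–Baxter equation preserves link patterns.

## 1. Introduction

A *pattern* is a partial matching of $\{1,\dots,L\}$, where $L\ge2$. The operator $e_i$ matches $i$ with $i+1$ and matches their former partners with each other. If only one former partner exists, it becomes unmatched. The operator $f_i$ makes $i$ and its partner, if any, unmatched. For $a,b\ge0$ put

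$$H(a,b)=a(1-f_1)+\sum_{i=1}^{L-1}(1-e_i)+b(1-f_L).$$

Then $-H$ generates a Markov chain. Since $e_1e_3\cdots$ sends all patterns to the same one, the kernel of $H$ is one-dimensional, spanned by the stationary distribution.

Take a rectangular piece of the square lattice in which every vertex has four edges. The edges that stick out are *external*. A *fully packed loop configuration* (FPL) colours the edges black and white, with two of each colour at every vertex. On some sides the external edges are required to alternate in colour, read clockwise from the bottom of the left side. The black ones on those sides are the *legs*, numbered in that order. The pattern $\pi(\varphi)$ of an FPL $\varphi$ matches two legs when a black path joins them.

We use the following sets of FPLs. In each case the subscript is the number of legs.

* $V_{2n}$ has $n$ rows and $2n-1$ columns. The left, top and right edges alternate, starting with black. The bottom edges are white.
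* $V_{2n+1}$ has $n$ rows and $2n+1$ columns, with the same alternation. Exactly one bottom edge, in any position, is black.
* $Q_L$ has $L$ rows and $L+1$ columns. The left and top edges alternate, starting with white. The bottom and right edges are black, except that for even $L$ the bottom edge of the last column is white.

For $\varphi\in Q_L$, let $v(\varphi)$ count the vertices of the bottom row with two black vertical edges. Let $v'(\varphi)$ count the vertices of the last column with two black horizontal edges.

**Theorem 1.** For every $L$,
$$H(0,0)\sum_{\varphi\in V_L}\pi(\varphi)=0 .$$

**Theorem 2.** For every $L$, $a$ and $b$,
$$H(a,b)\sum_{\varphi\in Q_L}a^{\lfloor v(\varphi)/2\rfloor}\,b^{v'(\varphi)/2}\,\pi(\varphi)=0 .$$

The set $V_{2n}$ is in bijection with vertically symmetric alternating sign matrices (ASMs) of size $2n+1$. Theorem 1 for even $L$ was conjectured by Razumov and Stroganov [RS2]. For the odd conjecture see [PRGN, G].

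Theorem 2 is the two-boundary conjecture of de Gier and Rittenberg [GR, §3]. At $b=0$ the last column is frozen, and the remaining $L\times L$ square encodes the vertically and horizontally symmetric ASMs of size $2L+3$. This case is the one-boundary conjecture [GR, §2]. At $(a,b)=(1,0)$ it is the mixed-boundary conjecture of Mitra, Nienhuis, de Gier and Batchelor [MNGB, G]. A smaller domain, proposed in [MNGB] for odd $L$ and $a=b=1$, is not treated here.

**Theorem 3**, stated in §4, expresses the whole ground state of the inhomogeneous periodic loop model, with $2n$ free parameters, as a sum over ASMs of products of local weights. It refines by link pattern the identity between the ASM partition function and the 2-staircase Schur function, which is the starting point of Biane, Cantini and Sportiello [BCS].

### Previous results

Cantini and Sportiello proved the periodic conjecture [RS1], on the square and on other "dihedral" domains [CS1]. They later proved a refinement with one spectral parameter, and asked how far parameters can be introduced on both sides of the correspondence [CS2]. Their proofs use the fact that gyration rotates link patterns, and a segment has no rotation.

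For open boundaries, sum rules and formulas for the stationary state were obtained in [DF2, DZ2, Z]. These do not identify its components with FPL counts. Theorem 1 is still recorded as a conjecture in September 2026 [HS, §9.4]. With all $2n$ parameters, the known periodic result was equality of the sums of the components [DZ1].

### Sources of the method

Lemma 4 applies Wieland's local rule [W] to half of the faces used in a gyration step. The weights in §2 are a loop form of the $\mathfrak{gl}(2|1)$ Perk–Schultz weights [PS]. They were suggested by the integrability of the two-colour FPL model [JZ]. Moving one parameter through all the legs follows [DF1, CS2]. The U-turns in §6 follow Sklyanin [Sk] and Kuperberg [K].

## 2. A loop model on oriented lines

Put $[u]=\sin(\pi u/3)/\sin(\pi/3)$. Then $[1]=[2]=1$, $[3-u]=[u]=-[-u]$, and

$$[u]+[1-u]=[1+u],\qquad [u]^2+[u][1-u]+[1-u]^2=1. \tag{1}$$

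A *network* is a planar arrangement of oriented lines with a complex label at each crossing. Colour its edges black and white. A crossing with label $u$ has the following allowed states.

| State | Weight |
|---|---|
| all four edges white | $[1+u]$ |
| one line black, the other white | $[u]$ |
| a *turn*: the incoming edge of one line and the outgoing edge of the other are black and joined, the others white | $1$ |
| all black, each incoming edge joined to the outgoing edge of the other line | $[1-u]$ |
| all black, the two incoming edges joined and the two outgoing edges joined | $[u]$ |

Fix the colours of the external edges. The *value* of the network is the sum, over all configurations, of the product of the weights times the matching induced on the black external edges. Closed loops are erased. When black paths are allowed to have dead ends, a point whose path reaches one is unmatched, and a path with two dead ends is erased.

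Values are compatible with gluing. The weights are invariant under reflection and under reversal of all lines.

A crossing of two parallel black lines acts as $[1+u]R_i(u)$, where

$$R_i(u)=\frac{[1-u]+[u]e_i}{[1+u]}=e_i+\frac{[1-u]}{[1+u]}(1-e_i).$$

Thus $R_i(0)=1$, $R_i(u)R_i(-u)=1$ and $R_i(u)e_i=e_i$.

Viewed along two antiparallel lines, a crossing acts as

$$X(u)=[u]\,I+[1-u]\,E+C. \tag{2}$$

Here $I$ is the identity, with each line keeping its colour. Both $E$ and $C$ vanish if the two colours differ. The operator $E$ fixes a white pair and acts as cup–cap on a black pair. The operator $C$ replaces a white pair by a black cup, and caps off a black pair, leaving a white one.

We have $E^2=C^2=E$ and $EC=CE=C$. Also $X(4-u)=-[1-u]I-[u]E+C$. Hence (1) gives

$$X(u)X(4-u)=[u][u-1]\,I. \tag{3}$$

**Lemma 1 (Yang–Baxter equation).** Suppose three lines form a triangle. One line may be moved across the opposite crossing without changing the value in either of these cases.

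1. The triangle is not cyclically oriented, and the label of the corner that is neither its source nor its sink is the sum of the other two.
2. The triangle is cyclically oriented, and the labels sum to $4$.

*Proof.* In case 1, draw all three lines in the same direction and fix the external colours. The number $k$ of black strands is conserved, so both sides lie in the Temperley–Lieb algebra on $k$ strands with loop weight $1$.

For $k=0$ the claim is trivial. For $k=3$ it is the standard Yang–Baxter equation for $[1-u]+[u]e_i$. For $k=1$ it is the six-vertex equation [Ba] with weights $([1+u],[u],1)$.

For $k=2$ it suffices to apply the two characters $e\mapsto1$ and $e\mapsto0$. They give the six-vertex weights $([1+u],[u],[1])$ and $([2+u],[u],[2])$. These are the standard solutions with crossing parameters $\pi/3$ and $2\pi/3$.

For case 2, let lines $P,Q,S$ run across the picture, with $Q$ opposite to the other two. Write $X_{PQ}$ for the crossing that changes the order $PQ$ to $QP$. Starting from the order $QPS$, case 1 gives
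$$X_{PS}X_{QS}X_{QP}=X_{QP}X_{QS}X_{PS}$$
when the label of $X_{QP}$ is the sum $u+v$ of the other two. Multiply on the left and right by $X_{PQ}$ with label $4-u-v$. By (3),
$$X_{PQ}X_{PS}X_{QS}=X_{QS}X_{PS}X_{PQ}$$
for generic labels, and hence for all labels. This is case 2. ∎

### Grids

Orient each row and column of a grid, and give it a complex *tilt*. The crossing of a row of tilt $y$ and a column of tilt $x$ has label

* $1+x-y$ if their directions are (right, up) or (left, down);
* $1+y-x$ otherwise.

A side of the grid is *standard* if its external colours obey this rule: rows enter black and leave white, while columns enter white and leave black. The legs are the black external edges on standard sides. Black external edges on other sides have dead ends.

**Lemma 2 (sliding).** Let two neighbouring rows cross. Let $\delta$ be the tilt of the row that rises from left to right, minus the tilt of the other. Give the crossing label $\delta$ if the rows are parallel, and $2-\delta$ if they are antiparallel.

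(a) The crossing slides across any column without changing the value.

(b) Suppose the crossing lies beyond all the columns, has label $u$, and has fixed colours on its two outer edges. It contributes $[1+u]$ for parallel white ends, $[1+u]R_i(u)$ for parallel black ends, and $[u]$ for antiparallel ends of different colours.

(c) Suppose the left and right sides are standard. Interchanging neighbouring antiparallel rows does not change the value. Interchanging neighbouring parallel rows that carry legs $i,i+1$ and have tilts $z_i,z_{i+1}$ multiplies the value by $R_i(z_{i+1}-z_i)$.

*Proof.* (a) After reversing all lines if necessary, the rising row points right. Let $y,y'$ be the tilts of the rising and falling rows, and $x$ that of the column. The conditions of Lemma 1 are as follows.

| Rows | Up column | Down column |
|---|---|---|
| parallel | $\delta+(1+x-y)=1+x-y'$ | $\delta+(1+y'-x)=1+y-x$ |
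| antiparallel | $(1+x-y)+(1+y'-x)=2-\delta$ | $(1+y-x)+(1+x-y')+(2-\delta)=4$ |

(b) In each case conservation of black edges forces both lines to keep their colours.

(c) Insert a crossing at one end, slide it to the other, and use (b). ∎

The next lemma carries a leg across a side of the grid.

**Lemma 3 (reversing the top row).** Suppose the top side is standard. Suppose the top row points right, has tilt $y$ and standard ends, and carries leg $i$. Let the top legs $i+1,\dots,i+r$ belong to columns of tilts $x_1,\dots,x_r$. Reversing this row, and keeping its ends standard, multiplies the value by
$$R_{i+r-1}(x_r-y)\cdots R_i(x_1-y).$$

*Proof.* Under a standard top side, a row that is white before a crossing is also white after it. So for either orientation the row has exactly one turn, say in column $k$. The edges below the row have the same colours as those above it, except in column $k$. For fixed $k$, the rest of the grid therefore contributes the same vector for both orientations.

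For the right-pointing row, a column of tilt $x$ contributes:

* $[1+x-y]$ if it lies to the right of $k$;
* $[1+y-x]$ if it lies to the left of $k$ and points down;
* $[1+y-x]R(y-x)$ if it lies to the left of $k$ and points up. This operator moves the row's leg one place to the left.

For the left-pointing row the scalar factors are the same, column by column. The operators are now $R(x-y)$, one for each up column to the right of $k$, and they move the leg to the right.

Apply the stated product to the right-pointing expression. It cancels the operators to the left of $k$ and supplies those to the right. If column $k$ points up, there is one further factor. It acts on two points joined by the turn, so it acts trivially. ∎

When all tilts vanish, all labels are $1$. The fourth state in the table then has weight $0$, and the others have weight $1$.

**Lemma 4 (partial gyration).** Consider FPLs whose external edges alternate, starting with black, along the first two, three or four sides in the order left, top, right, bottom. Fix any colours on the remaining sides.

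There is an orientation of the grid, with odd columns up, even columns down and rows alternating, that has the following property. Give it zero tilts, make the alternating sides standard, and keep the other external colours. Then its value is $\sum_\varphi\pi(\varphi)$.

If only two sides alternate, the bottom row points right exactly when the number of columns is even.

*Proof.* Let $(i,j)$ be the vertex in row $i$ from the bottom and column $j$ from the left, with $i,j\ge1$. Its parity is that of $i+j$. *Mark* the faces, including incomplete boundary faces, whose lower left corner $(i,j)$ has $i$ odd and $j\equiv\gamma\pmod 2$. If the right side does not alternate, choose $\gamma$ so that no face on that side is marked.

Every vertex lies on exactly one marked face. Every marked boundary face has one black and one white external edge.

Orient the edges of marked faces from even to odd vertices, and all other edges from odd to even. This orients the lines as stated, with the bottom row pointing right exactly when $\gamma$ is odd. At each vertex the two marked edges are both incoming or both outgoing.

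Now exchange the colours on every marked face, unless it is a complete square with alternating colours. This is an involution. If $k$ of the two marked edges at a vertex were black, then $2-k$ are black afterwards. So the FPL condition becomes equality of the numbers of incoming and outgoing black edges. This is a bijection onto the grid configurations of weight $1$.

In both models, two black marked edges at a vertex are joined, as are two black unmarked edges. Paths enter a marked face at its vertices with $k=1$, and these vertices are unchanged. Four path ends occur only on an alternating square, which was left alone. Every other marked face has at most two path ends, counting its black external edge, so their pairing is forced. Thus the pattern is preserved.

To find the new boundary colours, put arrows on the original FPL: from odd to even on black edges, and from even to odd on white edges. Alternation makes the external arrows point inward on the left and right, and outward on the top and bottom. After recolouring, an external edge is black exactly when its arrow agrees with the orientation of its line. This is the standard rule. ∎

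From now on write

$$p=[1+y],\quad m=[1-y],\quad s=[y],\quad \mu=pm,\quad \varepsilon=\frac{\pi y}{3\sqrt3}.$$

Then $p-m=s$, $p^2-1=ms$, and $\mu=1-s^2$ is even in $y$. The symbol $\equiv$ will mean equality modulo $y^2$. We have

$$p\equiv1+\varepsilon,\quad m\equiv1-\varepsilon,\quad s\equiv2\varepsilon,\quad R_i(-y)\equiv1+2\varepsilon(1-e_i). \tag{4}$$

## 3. Proof of Theorem 1

Take the grid that Lemma 4 associates with $V_L$, summing over the position of the black bottom edge when $L$ is odd. Keep the column tilts zero, but allow any orientations and tilts for the rows.

**Lemma 5.** The value is an even function of the tilt $y$ of the bottom row.

*Proof.* By mirror symmetry, which negates tilts, we may assume that the bottom row points right.

Let $L=2n$. The edges below the row are white. So the row changes from black to white by a turn in an odd column, and from white to black by a turn in an even column. It starts black, ends white, and crosses $2n-1$ columns. Hence every maximal run of crossings without a turn has even length. The weights in a run alternate between $p$ and $m$. A row with $k$ turns therefore has weight $\mu^{(2n-1-k)/2}$, which is even in $y$.

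Let $L=2n+1$, and call the value $\Phi(y)$. Conservation forces the black bottom edge to lie in an up column. Add a right-pointing row of tilt $t$ underneath, with white edges below it. This gives a grid of type $V_{2n+2}$. Call its value $\widetilde\Phi(t,y)$.

By the previous paragraph, $\widetilde\Phi(t,y)$ is a polynomial of degree at most $n$ in $\mu(t)$. The coefficient of $\mu(t)^n$ comes from a single turn, in any up column. It is $\Phi(y)$ with the unmatched leg joined to the new leg.

By Lemma 2(c), $R_1(y-t)\widetilde\Phi(t,y)=\widetilde\Phi(y,t)$, and this is even in $y$. Divide by $\mu(t)^n$ and let $t\to i\infty$. The operator $R_1(y-t)$ tends to an invertible limit independent of $y$. Hence $\Phi(y)$ is even. ∎

At zero tilts, Lemmas 2(c) and 3 let us bring any row to the top and reverse it without changing the value. By Lemma 4, the value is then $\Phi=\sum_{V_L}\pi(\varphi)$ for every orientation of the rows.

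Now point all rows right. Give the bottom row tilt $y$ and the others tilt $0$, and call the value $F(y)$. Move this row to the top, reverse it, and move it back to the bottom. By Lemmas 2(c) and 3, the new value is

$$F^*(y)=R_{L-1}(-y)\cdots R_1(-y)\,F(y).$$

Both $F$ and $F^*$ are even by Lemma 5, so $F\equiv F^*\equiv\Phi$. By (4), $\sum_i(1-e_i)\Phi=0$. ∎

## 4. The periodic correspondence with all parameters

Let $\Psi(z_1,\dots,z_{2n})$ be the ground state of the inhomogeneous $O(1)$ loop model on a cylinder, in additive variables and normalized to have sum $1$. We use these properties from [DZ1]: it is meromorphic, it is supported on noncrossing perfect matchings, rotating its variables rotates the patterns, and

$$\Psi(\dots,z_{i+1},z_i,\dots)=R_i(z_{i+1}-z_i)\,\Psi(\dots,z_i,z_{i+1},\dots).$$

**Theorem 3.** Orient the lines of the $n\times n$ grid arbitrarily, and make all four sides standard. Let $z_j$ be the tilt of the line carrying leg $j$, and put $\zeta_j=e^{2\pi iz_j/3}$. Then the value of the grid is

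$$3^{-\binom n2}\prod_{j=1}^{2n}\zeta_j^{-(n-1)/2}\;s_{(n-1,n-1,\dots,1,1,0,0)}(\zeta)\;\Psi(z).$$

*Proof.* Call the value $\Phi$. After rotating the numbering, assume that leg $1$ belongs to a row. Carry this leg once clockwise around the square. To do so, use Lemma 2(c), Lemma 3 at the top, and Lemma 3 rotated by $180^\circ$ at the bottom. This gives $S\Phi=\Phi$, where

$$S=\rho\,R_{2n-1}(z_{2n}-z_1)\cdots R_1(z_2-z_1)$$

and $\rho$ relabels $j$ as $j+1$ modulo $2n$. The stated properties of $\Psi$ give $S\Psi=\Psi$.

Suppose $0<z_j-z_1<1$ for all $j>1$. Then $S$ is stochastic and gives positive probability to $\rho$ and to each $\rho e_i$. Since $\rho$ has finite order, every pattern can reach $(12)(34)\cdots$. The fixed space of $S$ is therefore one-dimensional. So $\Phi=Z\Psi$, where $Z$ is the sum of the coefficients of $\Phi$. This identity extends analytically to all $z$.

In $Z$, an all-black crossing has total weight $[1+u]$. Put an arrow along each black edge and against each white edge. Then $Z$ is the domain-wall six-vertex partition function with weights $[1+y-x]$, $[1+x-y]$ and $1$. By the theorem of Stroganov and Okada [St, O], recalled in [BCS, §1.2], it equals the stated scalar. ∎

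At $z=0$, Lemma 4 turns Theorem 3 into the Cantini–Sportiello theorem for the square.

## 5. A line running along an open wall

An *open wall* with parameter $\alpha$ is a side of a grid whose external edges are weighted as follows. There is a bit $d\in\{0,1\}$ between consecutive external edges, and one at each end of the side.

* An edge between unequal bits is white and has weight $1$.
* An edge between two zeros is black, has a dead end, and has weight $\alpha$.
* Two adjacent ones are forbidden.

Put $a=\alpha^2$. We study a right-pointing row of tilt $y$ just above such a wall. The columns have tilt $0$ and alternate in direction. An edge of the row has *type A* if it precedes an up column or follows a down column. Otherwise it has *type B*.

Write a black edge as $c+o$, where $c$ is the edge cut in the middle, and $o$ is the uncut edge minus the cut edge. Write $w$ for a white edge. A path containing an $o$ together with a $c$ or a dead end contributes zero. So in every surviving term, the outer edges of the row in state $o$ are joined consecutively in pairs. The combination of matchings contributed by a term thus depends only on the states of its outer edges.

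Its coefficient is a matrix product on the six states $w_d,c_d,o_d$, where $d$ is the bit below a horizontal edge. The weights in §2 give the following transitions from left to right. Each triple lists the result when the edge above the crossing has state $w$, $c$, $o$ respectively.

| State | Up column | Down column |
|---|---|---|
| $w_0$ | $(pw_1+\alpha c_0,\ \alpha mw_0,\ 0)$ | $(mw_1,\ c_1+\alpha pw_0,\ o_1)$ |
| $w_1$ | $(pw_0,\ 0,\ 0)$ | $(mw_0,\ c_0,\ o_0)$ |
| $c_0$ | $(mc_1,\ w_1+\alpha pc_0,\ \alpha mo_0)$ | $(pc_1+\alpha w_0,\ \alpha mc_0,\ -\alpha so_0)$ |
| $c_1$ | $(mc_0,\ w_0,\ 0)$ | $(pc_0,\ 0,\ 0)$ |
| $o_0$ | $(mo_1,\ 0,\ w_1+\alpha sc_0)$ | $(po_1,\ 0,\ \alpha pc_0)$ |
| $o_1$ | $(mo_0,\ 0,\ w_0)$ | $(po_0,\ 0,\ 0)$ |

Put $\lambda=1-aps$, and define vectors for the two edge types:

| $i$ | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| $A_i(y)$ | $c_0$ | $o_1$ | $\lambda o_0$ | $mw_1$ | $c_1+\alpha pw_0$ | $m(w_0+\alpha sc_1)$ |
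| $B_i(y)$ | $w_0$ | $mo_0$ | $\lambda mo_1$ | $mc_1$ | $w_1+\alpha pc_0$ | $m(c_0+\alpha sw_1)$ |

These are bases when $m\lambda\ne0$. Whenever they are bases at $-y$, define the *bounce* $K(y)$ by
$$A_i(-y)\mapsto A_i(y)\ \text{ on type A},\qquad B_i(-y)\mapsto B_i(y)\ \text{ on type B}.$$
It does not mix $o$-states with other states, so it can be inserted on an edge.

**Lemma 6.** Put $K(y)$ on an edge of the row, with tilt $-y$ before it and $y$ after it. The value is independent of the position of the bounce.

*Proof.* Substitute the vectors into the transition table, using $p-m=s$ and $p^2-1=ms$. The result is:

| $i$ | $A_i$ through an up column | $B_i$ through a down column |
|---|---|---|
| 1 | $(B_4,\ B_5,\ \alpha B_2)$ | $(A_4,\ A_5,\ A_2)$ |
| 2 | $(B_2,\ 0,\ B_1)$ | $(\mu A_2,\ 0,\ \alpha\mu A_1)$ |
| 3 | $(B_3,\ 0,\ (1-as^2)B_5-\alpha B_6)$ | $(\mu A_3,\ 0,\ 0)$ |
| 4 | $(\mu B_1,\ 0,\ 0)$ | $(\mu A_1,\ 0,\ 0)$ |
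| 5 | $(\alpha B_5+B_6,\ (1+a\mu)B_1,\ 0)$ | $(\alpha A_5+A_6,\ (1+a\mu)A_1,\ A_3)$ |
| 6 | $(\mu B_5,\ \alpha\mu B_1,\ 0)$ | $(\mu A_5,\ \alpha\mu A_1,\ 0)$ |

Every coefficient is even in $y$. So the bounce intertwines the transitions at $-y$ and at $y$. ∎

By (4), $K(y)\equiv1-2\varepsilon D_A$ on type A and $K(y)\equiv1-2\varepsilon D_B$ on type B, where:

| | $w_0$ | $w_1$ | $c_0$ | $c_1$ | $o_0$ | $o_1$ |
|---|---|---|---|---|---|---|
| $D_A$ | $w_0-2\alpha c_1$ | $w_1$ | $0$ | $2ac_1-2\alpha w_0$ | $2ao_0$ | $0$ |
| $D_B$ | $0$ | $2aw_1-2\alpha c_0$ | $c_0-2\alpha w_1$ | $c_1$ | $o_0$ | $(1+2a)o_1$ |

Both matrices are symmetric. They therefore act by the same formulas on a vector attached to the right end of the row.

## 6. Proof of Theorem 2

The claim is polynomial in $a,b$, so we may assume $a=\alpha^2>0$ and $b=\beta^2>0$.

### The grid

Remove the bottom row and last column of $Q_L$. Apart from the corner, each removed vertex has a black external edge and exactly one other black edge. Record the edges along the removed row and column as bits, with $1$ for black.

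This leaves a rectangle with $L-1$ rows and $L$ columns. It has an open wall with parameter $\alpha$ at the bottom and one with parameter $\beta$ on the right. The bits at the bottom left and top right are $0$. At the corner, the pair (bottom bit, right bit) obeys this rule:

* For odd $L$, it is $(0,0)$, with weight $1$.
* For even $L$, it is $(0,1)$ with weight $\alpha$, or $(1,0)$ with weight $\beta$.

The number $v$ is even in the case $(0,1)$ and odd in the other two. The corner contributes to $v'$ only in the case $(1,0)$. So the total weight is always $\alpha\,a^{\lfloor v/2\rfloor}b^{v'/2}$.

Apply Lemma 4. The value $\Phi$ of the resulting grid is $\alpha$ times the sum in Theorem 2. Its top row points right. If $L$ is even, add a left-pointing row on top and set the new top bit to $1$. This row is forced to be white and does not change $\Phi$.

There are now $2\nu$ rows, where $\nu=\lfloor L/2\rfloor$. Group them into consecutive pairs, so that the $i$th pair from the bottom carries leg $i$. The leg is on the lower row of the pair for even $L$, and on the upper row for odd $L$.

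### Deforming one pair

Put $\sigma=(-1)^L$, $\eta=\sigma y$ and $\hat\varepsilon=\sigma\varepsilon$, with $y$ near $0$. Here and in Steps 1 and 2, we draw the lower row of each pair pointing right. For odd $L$ this means reversing all lines, which changes no weight.

Give the lower and upper rows of pair $i$ the tilts $\eta$ and $-\eta$. The row carrying the leg then has tilt $y$. Replace their two wall ends by a U-turn, travelled upward along the right wall, that carries the operator
$$U=\bigl(1+b[\eta][1-\eta]\bigr)K(1-\eta).$$
Here $K$ is the type B bounce with parameter $\beta$, and the picture of §5 is rotated by $90^\circ$. Call the resulting value $\Phi_i(y)$.

To compute $U$, evaluate $p,m,s$ at $\eta$ for this paragraph. Their values at the tilts $\eta-1$ and $1-\eta$ are $(s,p,-m)$ and $(p,s,m)$. Hence $K(1-\eta)$ is analytic near $\eta=0$, and it sends

$$w_0\mapsto w_0,\quad po_0\mapsto so_0,\quad pc_1\mapsto sc_1,\quad p(1+bsm)o_1\mapsto s(1-bpm)o_1,$$
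$$w_1+\beta sc_0\mapsto w_1+\beta pc_0,\qquad p(c_0-\beta mw_1)\mapsto s(c_0+\beta mw_1).$$

Let $U_{dd'}$ be the part of $U$ with bit $d$ below and bit $d'$ above. Write it as a vector attached to the two row ends, lower row first. In this notation $cc$ is two dead ends and $cc+oo$ is a black cup. To first order,

$$\begin{aligned}
U_{00}&\equiv(1+2b\hat\varepsilon)\,ww+b\,cc+2\hat\varepsilon(cc+oo), & U_{01}&\equiv\beta(1+\hat\varepsilon)\,cw,\\
U_{11}&\equiv ww+2\hat\varepsilon(cc+oo)-2b\hat\varepsilon\,oo, & U_{10}&\equiv\beta(1+\hat\varepsilon)\,wc.
\end{aligned}\tag{5}$$

At $y=0$ these are the weights of two consecutive wall edges. Therefore $\Phi_i(0)=\Phi$.

### Step 1: moving the pair upward

We claim that
$$\Phi_{i+1}(y)=R_i(-y)\,\Phi_i(y). \tag{6}$$

Consider the grid in which an undeformed pair lies between the two deformed rows. At the right end, the deformed line runs up the wall across this pair. By Lemma 6, we may put $U$ either before or after these two crossings. In both cases their labels are $\eta$ for the parallel crossing and $2-\eta$ for the antiparallel one, as Lemma 2 requires.

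Slide both crossings to the left end and use Lemma 2(b). If $U$ comes before them, we obtain $\Phi_i$, and the parallel crossing involves the two upper rows. If $U$ comes after them, we obtain $\Phi_{i+1}$, and it involves the two lower rows. The scalar factor is $[1+\eta][2-\eta]$ in both cases.

For even $L$ the lower rows carry the legs, so $\Phi_i=R_i(y)\Phi_{i+1}$. For odd $L$ the upper rows carry them, so $R_i(-y)\Phi_i=\Phi_{i+1}$. This proves (6).

### Step 2: the bottom pair

We claim that
$$\Phi_1(y)\equiv\bigl(1+\sigma\varepsilon+2a\varepsilon(1-f_1)\bigr)\Phi. \tag{7}$$

Call the lower and upper rows of the pair row 1 and row 2. Fix the bit $d'$ above the pair. Together, $U$ and the corner weight form a vector $\kappa(\eta)$. Its indices are the end states of rows 1 and 2, and the last bit of the bottom wall, which we write as a subscript:

$$\kappa=(U_{0d'})_0\quad(L\text{ odd}),\qquad \kappa=\alpha(U_{1d'})_0+\beta(U_{0d'})_1\quad(L\text{ even}).$$

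Put $X=X(2)$. By (2), it fixes $cw$, $wc$ and $oo$, and it sends $ww\mapsto cc+oo$ and $cc\mapsto ww-oo$. Also
$$X^2=I,\qquad X(2-2\eta)\equiv X+2\hat\varepsilon(I+E),$$
where $E\,ww=ww$, $E\,cc=cc+oo$ and $E\,oo=0$.

Let $D_A$ act on row 1 and the bit, and let $D_B$ act on row 2 and the bit. We first prove the *corner identity*

$$(1+2\hat\varepsilon D_B)\,X\,(1-2\hat\varepsilon D_A)\,\kappa(\eta)\equiv X(2-2\eta)\,\kappa(-\eta). \tag{8}$$

Write $\kappa\equiv\kappa^0+\hat\varepsilon\kappa^1$. Then (8) is equivalent to $\kappa^1=\Gamma\kappa^0$, where $\Gamma=D_A-XD_BX+X(I+E)$. The table of $D_A$ and $D_B$ gives

$$\begin{aligned}
\Gamma\,ww_0&=2cc_0+2oo_0, & \Gamma\,ww_1&=2cc_1+2(1-a)oo_1,\\
\Gamma\,cc_0&=2ww_0, & \Gamma\,cc_1&=2ww_1,\\
\Gamma\,cw_0&=cw_0, & \Gamma\,cw_1&=cw_1-2\alpha\,oo_0,\\
\Gamma\,wc_0&=wc_0+2\alpha\,oo_1.
\end{aligned}$$

By (5), the four cases are:

| $L$, $d'$ | $\kappa^0$ | $\kappa^1$ |
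|---|---|---|
| odd, $0$ | $ww_0+b\,cc_0$ | $2b\,ww_0+2cc_0+2oo_0$ |
| odd, $1$ | $\beta\,cw_0$ | $\beta\,cw_0$ |
| even, $0$ | $\beta(\alpha\,wc_0+ww_1+b\,cc_1)$ | $\beta(\alpha\,wc_0+2b\,ww_1+2cc_1+2oo_1)$ |
| even, $1$ | $\alpha\,ww_0+b\,cw_1$ | $2\alpha\,cc_0+2\alpha(1-b)oo_0+b\,cw_1$ |

In each case $\kappa^1=\Gamma\kappa^0$, which proves (8).

Now perform three operations on the grid. To apply Lemma 6 to a left-pointing row, first reverse all lines.

1. Insert $K(\eta)$ on the first edge of row 1 and move it to the last edge, which has type A. The tilt of row 1 becomes $-\eta$.
2. Both rows now have tilt $-\eta$. Insert a crossing with label $2$ at their left end, where its weight is $1$, and slide it to the right end. Row 2 is now next to the wall.
3. Insert $K(-\eta)$ on the leftmost edge of row 2 and move it to the rightmost edge, which has type B. The tilt of row 2 becomes $\eta$.

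The vector at the right end is now the left side of (8). Replace it by the right side, and slide the crossing $X(2-2\eta)$ out to the left. To first order the result is $[2-2\eta]\,\Phi_1(-y)$.

Only the two insertions of bounces changed the value. The row with a white left end begins with a type B edge in state $w_0=B_1$, which the bounce fixes. The row carrying leg $1$ begins with a type A edge, on which we inserted $K(y)$. This fixes $c_0$ and multiplies $o_0$ by $1-4a\varepsilon$, to first order. Therefore

$$\bigl(1-4a\varepsilon(1-f_1)\bigr)\Phi_1(y)\equiv(1+2\sigma\varepsilon)\,\Phi_1(-y).$$

Comparing first-order terms gives (7).

### Step 3: the top pair

Return to the original orientations, and put $T(y)=R_{L-1}(-y)\cdots R_\nu(-y)$. We claim that
$$T(y)\Phi_\nu(y)\equiv\bigl(1+\sigma\varepsilon-2b\varepsilon(1-f_L)\bigr)\Phi. \tag{9}$$

The top pair consists of a right-pointing row $P$ of tilt $y$, which carries the leg, and a left-pointing row $P'$ of tilt $-y$. Let $d'$ be the top bit, which is $1$ for even $L$ and $0$ for odd $L$.

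For $\kappa$ in the span of $ww,cc,oo$, attach $\kappa$ to the right ends of these rows and set the bit below them to $d'$. Let $Y_+[\kappa]$ be $T(y)$ times the value when $P$ is below $P'$. Define $Y_-[\kappa]$ likewise with $P$ above $P'$.

The proof of Lemma 3 gives two facts about rows under standard top colours.

* If $P'$ has a white right end, it is entirely white and contributes $m^L$.
* If $P$ has a black right end, it is entirely black and contributes $p^LT(y)^{-1}$, with its right end regarded as point $L$.

In either case the colours below the row are again standard.

Let $G(y)$ be the value with the pair replaced by a single right-pointing row with tilt $y$ and standard ends, keeping the bit $d'$ below it. Put $g(y)=m^LT(y)G(y)$. The two facts above, together with Lemma 3 applied to $P'$, give

$$Y_+[ww]=g(y),\qquad Y_-[cc+oo]=g(-y),\qquad Y_-[cc]=f_L\,g(-y).$$

The remaining term of $U$, whose lower bit is $1-d'$, has $P$ cut and $P'$ white. To first order it contributes $\beta(1+\sigma\varepsilon)g_*$ to $T\Phi_\nu$, where $g_*$ is independent of $y$ and $f_Lg_*=g_*$.

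Set $h(y)=Y_-[ww]$. Lemma 2 gives
$$[2+2y]\,Y_+[\kappa]=Y_-[X(2+2y)\kappa]. \tag{10}$$
For $\kappa=ww$ this reads
$$[2+2y]\,g(y)=g(-y)-[2y]\,h(y).$$

Write $g(y)\equiv g_0+\varepsilon g_1$ and $h(y)\equiv h_0+\varepsilon h_1$. We have $[2+2y]=1-2\varepsilon-6\varepsilon^2+O(\varepsilon^3)$ and $[2y]=4\varepsilon+O(\varepsilon^3)$. Compare the terms of orders $\varepsilon$ and $\varepsilon^2$. The second-order coefficient of $g$ cancels, and we find

$$g_1=g_0-2h_0,\qquad h_1=2g_0-h_0. \tag{11}$$

At $y=0$, equation (10) also gives $Y_+[cc+oo]=h_0$ and $Y_+[oo]=(1-f_L)g_0$.

For even $L$, use $Y_+$ and $U_{11}$. Then $\Phi=g_0+\beta g_*$, and
$$T\Phi_\nu\equiv\Phi+\varepsilon\bigl(g_1+2h_0-2b(1-f_L)g_0+\beta g_*\bigr).$$
By (11), the bracket equals $\Phi-2b(1-f_L)\Phi$.

For odd $L$, use $Y_-$ and $U_{00}$, with $\hat\varepsilon=-\varepsilon$. Then $\Phi=h_0+bf_Lg_0+\beta g_*$, and
$$T\Phi_\nu\equiv\Phi+\varepsilon\bigl(h_1-2bh_0-bf_Lg_1-2g_0-\beta g_*\bigr).$$
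By (11), the bracket equals $-\Phi-2b(1-f_L)\Phi$. This proves (9).

### Conclusion

By (6), $T(y)\Phi_\nu(y)=R_{L-1}(-y)\cdots R_1(-y)\Phi_1(y)$. Substitute (4), (7) and (9), and compare the coefficients of $\varepsilon$:

$$\sigma\Phi-2b(1-f_L)\Phi=\sigma\Phi+2a(1-f_1)\Phi+2\sum_{i=1}^{L-1}(1-e_i)\Phi.$$

This is $H(a,b)\Phi=0$. ∎
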